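\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa_\alpha}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[$\alpha$-harmonic measure and rectifiability]{Harmonic measure, equilibrium measure, and rectifiability in the theory of Riesz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

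\begin{abstract}
We prove that an Ahlfors regular set $A\subset\R^n$ of dimension $n-1$ is uniformly rectifiable if and only if, for every $\alpha\in(1,2)$, its $\alpha$-harmonic measure $\e_y^A$ is an $A_\infty$ weight with respect to Hausdorff measure. For $A$ compact, the same is true of the $\alpha$-Riesz equilibrium measure. In contrast with the case $\alpha=2$, no connectivity condition appears. The direct implication is the counterpart for Riesz kernels of the theorems of Dahlberg and David--Jerison. We also show that if $A$ is arbitrary, $n-2<d<n$, and $E\subset A$ has finite $d$-dimensional measure and positive lower density, then $\e_y^A$ is singular with respect to $\Ha^d|_E$ for all but countably many $\alpha\in(n-d,2)$, unless $d=n-1$ and $E$ has a rectifiable part. Consequently, on any Ahlfors regular set and for all but countably many orders, the absolutely continuous part of $\e_y^A$ is equivalent to Hausdorff measure on the rectifiable part of $A$.
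\end{abstract}

\subjclass[2020]{Primary 31C15; Secondary 28A75, 31B15, 42B37}
\keywords{Riesz balayage, $\alpha$-harmonic measure, Riesz equilibrium measure, uniform rectifiability, uniformly distributed measures}

\maketitle

\section{Introduction and preliminaries}

Zorii \cite{Z2} found the closed support of the inner $\alpha$-harmonic measure of an arbitrary set, and decided when this measure is absolutely continuous with respect to capacity. We ask how the measure is spread over its support, and specifically when it is absolutely continuous with respect to Hausdorff measure. For $\alpha=2$ this question has been central to potential theory since the theorem of F.~and M.~Riesz. For $\alpha<2$ and sets without interior points, little was known beyond smooth hypersurfaces. In this section we fix the terminology and summarize our results.

\subsection{Riesz potentials and $\alpha$-harmonic measure}

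Let $n\ge2$ and $0<\alpha<2$. Write $\ka\mu(x):=\int|x-z|^{\alpha-n}\,d\mu(z)$. The \emph{$\alpha$-harmonic measure} $\e_y^A$ is the inner $\alpha$-Riesz balayage to $A\subset\R^n$ of the unit mass $\e_y$ at $y$ \cite{Z1,Z2}. The order $\alpha$ is suppressed in this notation. The \emph{Green function} $u:=\ka\e_y-\ka\e_y^A$ satisfies
\begin{equation}\label{green}
u\ge0\ \text{ on }\R^n\setminus\{y\},\qquad u=0\ \text{ n.e.\ on }A,
\end{equation}
where ``n.e.'' allows an exceptional set of inner capacity zero.\footnote{In \cite{Z1,Z2} it is assumed that $n\ge3$. For sets that are not closed we use only \eqref{green} and covariance under similarities.}

If $A$ is closed and $y\notin A$, then $\e_y^A$ is the classical balayage \cite{L}. It is the distribution of the point at which the isotropic $\alpha$-stable process started at $y$ first hits $A$ \cite{BH}, so its mass is at most $1$. For $A$ compact we also admit the pole $y=\infty$, setting $\ka\e_\infty:=1$ and $\e_\infty^A:=\gamma_A$, the \emph{equilibrium measure}. Then \eqref{green} still holds.

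\subsection{Regular and uniformly rectifiable sets}

Balls $B(x,r)$ are open, and $\Ha^d$ is Hausdorff measure. The signs $\lesssim$ and $\approx$ denote inequalities up to constants that depend only on the fixed data. A measure $\sigma$ has \emph{$d$-growth} if $\sigma(B(x,r))\lesssim r^d$ for all $x$ and $r$. In that case
\begin{equation}\label{pot}
\ka(\sigma|_{B(x,r)})\lesssim r^\beta\ \text{ on }\R^n,\quad\text{provided that }\ \beta:=d-n+\alpha>0.
\end{equation}
In particular, $\sigma$ then vanishes on Borel sets of inner capacity zero.

A closed set $A$ with more than one point is (Ahlfors) \emph{$d$-regular} if $\sigma:=\Ha^d|_A$ satisfies $\sigma(B(\xi,r))\approx r^d$ for $\xi\in A$ and $0<r\le\diam A$. Radii are always finite. Such a set is polar when $\beta\le0$, so for $d<n$ the relevant range is
\[
n-2<d<n,\qquad n-d<\alpha<2.
\]

\begin{definition}
The $\alpha$-harmonic measure of a $d$-regular set $A$ is \emph{of class $A_\infty$} if there are $C,\theta>0$ such that
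\begin{equation}\label{Ainf}
\frac1C\Bigl(\frac{\sigma(E)}{\sigma(B)}\Bigr)^{1/\theta}\le\frac{\e_y^A(E)}{\e_y^A(B)}\le C\Bigl(\frac{\sigma(E)}{\sigma(B)}\Bigr)^{\theta}
\end{equation}
whenever $B=B(\xi,r)$, $\xi\in A$, $r\le\diam A$, $y\notin A\cup B(\xi,2r)$, and $E\subset B$ is Borel.
\end{definition}

Then $\e_y^A$ and $\sigma$ are mutually absolutely continuous, and the density satisfies a reverse H\"older inequality.

A regular set carries systems of \emph{dyadic cubes}. These are nested partitions into sets $Q$ with centres $x_Q\in Q$ and sides $\ell(Q)$. The side decreases geometrically with the generation, and $Q$ lies between the traces on $A$ of two balls about $x_Q$ of radii $\approx\ell(Q)$. By \cite[Theorem~4.1]{HK}, there are finitely many systems such that each $A\cap B(\xi,s)$ is contained in a cube of side $\approx s$ belonging to one of them.

Let now $d=n-1$. A set $\mathcal B\subset A\times(0,\diam A)$ is a \emph{Carleson set} if $\int_0^r\int_{B(\xi,r)}1_{\mathcal B}\,d\sigma\,ds/s\lesssim r^{n-1}$ for all $\xi\in A$ and $r\le\diam A$. The set $A$ is \emph{uniformly rectifiable} if a fixed proportion of every $A\cap B(\xi,r)$ is covered by an image of an $(n-1)$-dimensional ball of radius $r$ under a map with a fixed Lipschitz constant \cite{DS}. Lipschitz graphs and regular curves in the plane are examples. Put
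\[
D_{\xi,s}(\mu,\nu):=s^{-n}\sup_\varphi\Bigl|\int\varphi\,d(\mu-\nu)\Bigr|,
\]
where $\varphi$ is $1$-Lipschitz and vanishes off $B(\xi,s)$. For sets, put
\[
d_{\xi,s}(A,S):=s^{-1}\max\Bigl\{\sup_{A\cap B(\xi,s)}\dist(\cdot,S),\ \sup_{S\cap B(\xi,s)}\dist(\cdot,A)\Bigr\}.
\]
A measure $b\Ha^{n-1}|_L$, with $b\ge0$ and $L$ a hyperplane, is called \emph{flat}. Let $\tau(\xi,s)$ be the minimum of $D_{\xi,s}(\sigma,\nu)$ over flat $\nu$ if $s\le\diam A$, and let $\tau(\xi,s):=1$ otherwise. Thus $\tau\lesssim1$. We use two known theorems.

\begin{itemize}
\item[(T)] (Tolsa \cite[Theorem~1.2]{T}.) If $A$ is uniformly rectifiable, then
\[
\int_0^r\int_{B(\xi,r)}\tau(\zeta,s)^2\,d\sigma(\zeta)\,\frac{ds}s\lesssim r^{n-1}\quad\text{for }\xi\in A,\ r\le\diam A.
\]
\item[(DS)] (David and Semmes \cite[Part~II, Proposition~3.18]{DS}.) Suppose that for every $\epsilon>0$, the pairs $(\xi,s)$ such that $d_{\xi,s}(A,S)>\epsilon$ for all unions $S$ of hyperplanes form a Carleson set. Then $A$ is uniformly rectifiable.
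\end{itemize}

\subsection{Summary of the results}

Our main result (Theorems~\ref{direct} and~\ref{converse}) is that, for any $(n-1)$-regular set $A\subset\R^n$,
\[
A\text{ is uniformly rectifiable}\iff\e_y^A\text{ is of class }A_\infty\text{ for every }\alpha\in(1,2).
\]
For the implication from right to left, any set of orders with an accumulation point in $(1,2)$ suffices. If $A$ is compact, $\e_y^A$ may be replaced by $\gamma_A$. Thus uniform rectifiability can be read off from the Riesz equilibrium measures.

There is also a qualitative form. On a regular set, $\e_y^A$ dominates Hausdorff measure on the rectifiable part for every $\alpha\in(1,2)$ (Theorem~\ref{rectpart}). On an \emph{arbitrary} set and for all but countably many $\alpha$, it is singular with respect to Hausdorff measure on any given piece of finite measure and positive lower density that is purely unrectifiable or has nonintegral dimension (Theorem~\ref{singular}). Together these identify the absolutely continuous part of $\e_y^A$ on every regular set, for all but countably many orders (Corollary~\ref{structure}).

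\begin{remark}
For $\alpha=2$, the $A_\infty$ property was proved by Dahlberg \cite{Da} for Lipschitz domains and by David and Jerison \cite{DJ} for chord-arc domains. Absolute continuity implies rectifiability \cite{7A}. But uniform rectifiability does not imply absolute continuity, by an example of Bishop and Jones \cite{BJ}, and the characterization in \cite{5A} includes a quantitative connectivity condition. Our equivalence shows that this obstruction disappears as soon as $\alpha<2$.

For $1<\alpha<2$, absolute continuity of $\gamma_A$ on $C^\infty$ hypersurfaces is due to Hardin, Reznikov, Saff, and Volberg \cite[Theorem~2.7]{HRSV}. D\k{a}browski and Orponen \cite{DO} treated the logarithmic kernel on curves with H\"older continuous tangent. They proposed a regularity theory of Riesz equilibrium measures, including Lipschitz and fractal sets, as a programme. Colombo, Fern\'andez-Real, and Ros-Oton \cite{CFR} recently proved a fractional Dahlberg theorem in which $A$ is the whole complement of a Lipschitz domain. There the process jumps over the boundary and $\e_y^A$ has a Lebesgue density, so their problem is different from ours.
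\end{remark}

\begin{remark}
The proof of Theorem~\ref{direct} owes much to the work of David, Feneuil, and Mayboroda on degenerate elliptic operators with low-dimensional boundaries \cite{DFM,DM,F1,F2}. From there we take regularized distances, their control by Tolsa's coefficients, and Feneuil's ideas of comparing the gradient of such a distance with a divergence-free field and of estimating the logarithm of the Green function divided by the distance.

The converse results rest on a different idea, which is to vary the order of the kernel. A blow-up shared by many orders has constant potentials on its support for all of them, and analytic continuation in $\alpha$ shows that it is uniformly distributed. After that we use methods of Preiss, Marstrand, and Mattila \cite{P,KoP,KiP,M}.

We claim no converse for a single order. The regular Cantor sets with no dimension drop constructed in \cite{DJJ,CJT} suggest that exceptional orders do occur, since classical harmonic measure of a subset of a hyperplane is its $1$-harmonic measure.
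\end{remark}

\section{$\alpha$-harmonic measure and the Green function}

Let $P_t(x):=ct^\alpha(|x|^2+t^2)^{-(n+\alpha)/2}$, with $c$ chosen so that $\int P_t\,dx=1$. Constants, and potentials of measures that do not charge a ball, are $\alpha$-harmonic in that ball. We need the following form of Harnack's inequality.

\begin{lemma}\label{harnack}
If $v\ge0$ on $\R^n$ is $\alpha$-harmonic in $B(x,2s)$, then
\[
v(z)\approx(P_s*v)(x),\qquad|\nabla^jv(z)|\le C_js^{-j}v(x)\quad\text{for }z\in B(x,s),\ j\ge1.
\]
\end{lemma}

\begin{proof}
Take $x=0$. For $|z|<\varrho<2s$, the formula of M.~Riesz \cite[Chapter~I, Section~6]{L} reads
\[
v(z)=c\int_{|z'|>\varrho}\Bigl(\frac{\varrho^2-|z|^2}{|z'|^2-\varrho^2}\Bigr)^{\alpha/2}\frac{v(z')\,dz'}{|z-z'|^n}.
\]
The choice $\varrho=7s/4$ gives the derivative bounds and $v\approx v(0)$ on $B(0,3s/2)$. Combined with the choice $\varrho=3s/2$, $z=0$, this yields $(P_s*v)(0)\lesssim v(0)$. Averaging over $\varrho\in(s,3s/2)$ with $z=0$ gives the opposite inequality.
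\end{proof}

In particular, for $A$ closed, the null sets of $\e_y^A$ do not depend on $y\in\R^n\setminus A$.

Until the end of Section~\ref{sec-direct}, $A$ is $(n-1)$-regular, $1<\alpha<2$, $\beta=\alpha-1$, $y\notin A$, and $\omega:=\e_y^A$. Identify $\R^n$ with $\R^n\times\{0\}$. For $X=(x,t)$ with $t>0$, let $\rho=\rho(X):=\dist(X,A)$, and let $\xi_X\in A$ be a nearest point. The Caffarelli--Silvestre extension \cite{CS} of the Green function is
\begin{equation}\label{W}
W(X):=(P_t*u)(x)=|X-y|^{\alpha-n}-\int|X-\zeta|^{\alpha-n}\,d\omega(\zeta),
\end{equation}
the first term on the right being $1$ if $y=\infty$. It is positive and smooth, and $\dv(t^{-\beta}\nabla W)=0$. Comparison of the kernels gives
\begin{equation}\label{growth}
M^{-n}\lesssim\frac{W(x',Mt)}{W(x,t)}\lesssim M^\alpha\quad\text{if }M\ge1,\ |x-x'|\lesssim Mt.
\end{equation}

\begin{lemma}\label{cfms}
{\rm(a)} If $\xi\in A$, $s\le\diam A$, and $y\notin B(\xi,2s)$, then
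\[
\omega(B(\xi,s))\approx s^{n-\alpha}W(\xi,s).
\]
{\rm(b)} If $y\notin B(\xi_X,2\rho)$, then $W(X)\approx W(\xi_X,\rho)$.
\end{lemma}

\begin{proof}
(a) Let $\varphi\ge0$ be a standard bump function equal to $1$ on $B(\xi,s)$ and supported in $B(\xi,2s)$. Then $\varphi=\ka\psi$, where $\psi=c(-\Delta)^{\alpha/2}\varphi$ has integral zero and $|\psi(z)|\lesssim s^n(s+|z-\xi|)^{-n-\alpha}$. Hence
\[
\omega(B(\xi,s))\le\int\varphi\,d\omega=-\int u\psi\,dz\lesssim s^{n-\alpha}W(\xi,s).
\]
Conversely, $h:=u+\ka(\omega|_{B(\xi,s)})\ge u$ is $\alpha$-harmonic in $B(\xi,s)$. By Lemma~\ref{harnack}, $h\gtrsim W(\xi,s)$ on $B(\xi,s/2)$. Integrate this with respect to $\sigma$. Since $u=0$ $\sigma$-a.e., \eqref{pot} gives $s^{n-1}W(\xi,s)\lesssim s^\beta\omega(B(\xi,s))$.

(b) For $t\ge\rho/4$ use \eqref{growth}. Otherwise $\delta:=\dist(x,A)\approx\rho$ and $t<\delta/2$. As $u$ is $\alpha$-harmonic in $B(x,\delta)$, we have $u\approx W(x,\delta)\approx W(\xi_X,\rho)$ on $B(x,\delta/2)$. The kernel $P_t$ has mass $\approx1$ on $B(0,\delta/2)$ and is $\lesssim P_\delta$ outside this ball, and (b) follows.
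\end{proof}

Part (b) compares values of the Green function on different sides of $A$. This is the step that has no analogue for $\alpha=2$.

\section{On the absolute continuity of $\e_y^A$ on rectifiable sets}\label{sec-direct}

\begin{theorem}\label{direct}
Let $A\subset\R^n$ be $(n-1)$-regular and uniformly rectifiable, and let $1<\alpha<2$. Then the $\alpha$-harmonic measure of $A$ is of class $A_\infty$. If $A$ is compact, \eqref{Ainf} holds for $\gamma_A$ as well. The constants depend only on $n$, $\alpha$, and the constants of regularity and uniform rectifiability.
\end{theorem}

\subsection{Auxiliary results}

The first lemma is standard, cf.\ \cite{T,DM}. We include its proof for completeness.

\begin{lemma}\label{chain}
Let $\zeta\in A$, $s>0$, $s_l:=2^ls$, and $\tau_l:=\tau(\zeta,s_l)$. There is a flat measure $\nu=b\Ha^{n-1}|_L$ such that $b\approx1$, $L$ meets $B(\zeta,s/8)$, and
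\[
D_{\zeta,s_l}(\sigma,\nu)\lesssim\tau_0+\dots+\tau_l\quad\text{for all }l\ge0.
\]
\end{lemma}

\begin{proof}
For each $l$ there is a flat $\nu_l$ of density $\approx1$ whose plane meets $B(\zeta,s_l/8)$ and for which $D_{\zeta,s_l}(\sigma,\nu_l)\lesssim\tau_l$. If $\tau_l$ is small, the minimizer will do, as one sees by testing with $(s_l/8-|\cdot-\zeta|)^+$ and $(s_l-|\cdot-\zeta|)^+$. Otherwise take any plane through $\zeta$, with density $1$.

Put $\delta:=D_{\zeta,s_j}(\nu_j,\nu_{j+1})\lesssim\tau_j+\tau_{j+1}$. We claim that $D_{\zeta,s_l}(\nu_j,\nu_{j+1})\lesssim\delta$ for $l\ge j$. We may assume that $\delta$ is small. Let $L,L'$ be the two planes, and let $\varphi$ be a cutoff for $B(\zeta,s_j)$ equal to $1$ on $B(\zeta,s_j/2)$. Testing with $\varphi\dist(\cdot,L')$ shows that the mean of $\dist(\cdot,L')$ over $L\cap B(\zeta,s_j/2)$ is $\lesssim\delta s_j$. On $L$ this function is the modulus of an affine one. So there is an isometry $T:L\to L'$ with $|Tz-z|\lesssim\delta(s_j+|z-\zeta|)$. Testing with $s_j\varphi$ now shows that the densities differ by $O(\delta)$, and the claim follows. By the triangle inequality, $\nu:=\nu_0$ has the required properties.
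\end{proof}

For $X$ in the upper half-space define
\begin{gather*}
H(X):=\int\frac{(X-\zeta)\,d\sigma(\zeta)}{|X-\zeta|^{n+2-\alpha}},\qquad
I_j(X):=\int\frac{d\sigma(\zeta)}{|X-\zeta|^{n-1+j}}\quad(j=1,2),\\
\Phi:=c_*I_1^{2+\beta}I_2^{-1-\beta},\qquad V:=H-\nabla\Phi.
\end{gather*}
The first integral converges absolutely because $\alpha<2$. Its kernel is a multiple of $\nabla|X-\zeta|^{\alpha-n}$, so that $\dv(t^{-\beta}H)=0$.

If $\sigma$ is replaced by $b\Ha^{n-1}|_L$ and $\rho_L:=\dist(X,L)$, then $I_j=c_jb\rho_L^{-j}$ and $H=c_0b\nabla\rho_L^\beta$, with positive constants depending only on $n$ and $\alpha$. We fix $c_*>0$ so that $\Phi=c_0b\rho_L^\beta$ in this case. Thus \emph{$V$ vanishes for every flat measure}.

Fix $\xi_0\in A$ and $r\le\diam A/20$, and put $\mathbf B:=\{X:\ |X-\xi_0|<3r,\ t>0\}$.

\begin{lemma}\label{carleson}
On $\mathbf B$ we have $\Phi\approx\rho^\beta$ and $|H|+|\nabla\Phi|\lesssim\rho^{\beta-1}$. If $A$ is uniformly rectifiable, then
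\[
\int_{\mathbf B}\frac{|V|^2}{\Phi}\,t^{-\beta}\,dX\lesssim r^{n-1}.
\]
\end{lemma}

\begin{proof}
By regularity, the quantities
\begin{equation}\label{list}
\rho^{1-\beta}H,\qquad\rho^jI_j,\qquad\rho^{j+1}\nabla I_j\qquad(j=1,2)
\end{equation}
are bounded on $\mathbf B$, and $\rho^jI_j\gtrsim1$. This gives the pointwise estimates. It also shows that $\rho^{1-\beta}V$ is a Lipschitz function of the quantities \eqref{list} on their range. We claim that
\begin{equation}\label{V}
|V(X)|\lesssim\rho^{\beta-1}\sum_{l\ge0}2^{-l(1-\beta)}\tau(\zeta,2^ls)
\end{equation}
whenever $\zeta\in A$, $|X-\zeta|\le2\rho$, and $8\rho\le s\le16\rho$.

We may assume that $\tau_0$ is small. Take $\nu$ and $L$ from Lemma~\ref{chain}. If some $z\in L$ had $|z-X|<\rho/2$, then $B(z,\rho/2)$ would miss $A$, and testing with $(\rho/2-|\cdot-z|)^+$ would give $\tau_0\gtrsim1$. Hence $\rho/2\le\dist(X,L)\lesssim\rho$.

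Each of $H$, $I_j$, $\nabla I_j$ is the integral of $K(X-\cdot)$, where $K$ is smooth and homogeneous of degree $1-n-m$ with $m\ge1-\beta$. On $A\cup L$ we can write $K(X-\cdot)=\sum_{l\ge0}\varphi_l$, where $\varphi_l$ vanishes off $B(\zeta,s_l)$ and has Lipschitz constant $\lesssim s_l^{-n-m}$. Therefore
\[
\rho^m\Bigl|\int K(X-\cdot)\,d(\sigma-\nu)\Bigr|\lesssim\sum_l2^{-lm}(\tau_0+\dots+\tau_l)\lesssim\sum_l2^{-l(1-\beta)}\tau_l.
\]
Since $V$ vanishes for $\nu$, this proves \eqref{V}.

Square \eqref{V}, apply the Cauchy--Schwarz inequality, and average over the admissible $\zeta$ and $s$ with respect to $d\sigma\,ds/s$. Their total measure is $\approx\rho^{n-1}$. For fixed $(\zeta,s)$, the corresponding points $X$ satisfy $|X-\zeta|\le s/4$ and $\rho\approx s$, so the integral of $\rho^{\beta-2}\rho^{1-n}t^{-\beta}$ over them is $\lesssim1$. By Fubini's theorem,
\[
\int_{\mathbf B}\frac{|V|^2}{\Phi}\,t^{-\beta}\,dX\lesssim\sum_l2^{-l(1-\beta)}\int_0^{48r}\!\!\int_{B(\xi_0,9r)}\tau(\zeta,2^ls)^2\,d\sigma(\zeta)\,\frac{ds}s.
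\]
By (T) and the boundedness of $\tau$, the double integral is $\lesssim(1+l)r^{n-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{direct}}

Suppose first that $r\le\diam A/20$ and $y\notin B(\xi_0,20r)$. Write $B_0:=B(\xi_0,r)$ and
\[
k(\xi,s):=\frac{\omega(B(\xi,s))}{\sigma(B(\xi,s))},\qquad k_0:=k(\xi_0,r),\qquad f:=\log\frac{W}{k_0\Phi}.
\]
Let $g$ be the density with respect to $\sigma$ of the absolutely continuous part of $\omega$. We shall prove that
\begin{equation}\label{log}
\int_{B_0}\log^+(k_0/g)\,d\sigma\lesssim\sigma(B_0).
\end{equation}
By Lemmas~\ref{cfms} and~\ref{carleson} and by \eqref{growth},
\begin{equation}\label{f}
e^{f(X)}\approx k(\xi_X,\rho)/k_0,\qquad|f(X)|\lesssim1+\log(3r/\rho)\quad\text{on }\mathbf B.
\end{equation}

\emph{Step 1: a divergence identity.} Consider the field
\[
Z:=fH+k_0^{-1}e^{-f}\nabla W=fH+\Phi\nabla f+\nabla\Phi.
\]
Both $t^{-\beta}H$ and $t^{-\beta}\nabla W$ are divergence free, so
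\[
t^\beta\dv(t^{-\beta}Z)=H\cdot\nabla f-(\Phi\nabla f+\nabla\Phi)\cdot\nabla f=V\cdot\nabla f-\Phi|\nabla f|^2.
\]
Let $\psi$ be smooth, with $0\le\psi\le1$ and $|\nabla\psi|\lesssim1/r$, equal to $1$ for $|X-\xi_0|\le2r$ and supported in $|X-\xi_0|<3r$. Multiply the identity by $\psi^2t^{-\beta}$ and integrate over $t>\epsilon$, where $0<\epsilon<r/2$. The terms $\psi^2V\cdot\nabla f$ and $2\psi\Phi\nabla\psi\cdot\nabla f$ are absorbed by $-\psi^2\Phi|\nabla f|^2$. We obtain
\begin{multline*}
-\epsilon^{-\beta}\int_{t=\epsilon}\psi^2Z_{n+1}\,dx\\
\le\int_{\mathbf B}\Bigl(\frac{|V|^2}{2\Phi}+2\Phi|\nabla\psi|^2+2|\nabla\psi|\bigl(|fH|+|\nabla\Phi|\bigr)\Bigr)t^{-\beta}\,dX\lesssim r^{n-1}.
\end{multline*}
The last estimate follows from Lemma~\ref{carleson}, from \eqref{f}, and from the bound $\int_{\mathbf B\cap\{\rho\le s\}}t^{-\beta}\,dX\lesssim s^{2-\beta}r^{n-1}$, which holds by regularity.

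Put $Q_\epsilon(x):=\epsilon^{2-\alpha}(|x|^2+\epsilon^2)^{(\alpha-n-2)/2}$, and note that $\int Q_\epsilon\,dx$ is a finite constant. On the plane $t=\epsilon$ we have $\epsilon^{-\beta}H_{n+1}=Q_\epsilon*\sigma$ and, by \eqref{W}, $\epsilon^{-\beta}\partial_tW\le(n-\alpha)Q_\epsilon*\omega$. Hence
\begin{equation}\label{bdry}
-\int_{t=\epsilon}\psi^2f\,(Q_\epsilon*\sigma)\,dx\le Cr^{n-1}+(n-\alpha)\int_{t=\epsilon}\psi^2\,\frac\Phi W\,(Q_\epsilon*\omega)\,dx.
\end{equation}

\emph{Step 2: the boundary integrals.} Let $X=(x,\epsilon)\in\mathbf B$ and $\xi:=\xi_X$. By Lemma~\ref{cfms} and \eqref{growth},
\[
(2^j\rho)^{\alpha-n}\omega(B(\xi,2^j\rho))\lesssim2^{j\alpha}W(X)\quad\text{for }j\ge0,\ 2^j\rho\le6r.
\]
Summing over dyadic annuli and using $\alpha<2$, we get
\[
(Q_\epsilon*\omega)(x)\lesssim\epsilon^{2-\alpha}\bigl(\rho^{-2}W(X)+r^{\alpha-n-2}\omega(\R^n)\bigr).
\]
Also $W(X)\gtrsim(\rho/r)^\alpha W(\xi_0,r)$. So the integrand on the right of \eqref{bdry} is
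\[
\lesssim\epsilon^{1-\beta}\bigl(\rho^{\beta-2}+C'\rho^{-1}\bigr),
\]
where $C'$ may depend on $y$ and $B_0$ but not on $\epsilon$. The set of $x\in B(\xi_0,3r)$ with $\dist(x,A)\le s$ has volume $\lesssim sr^{n-1}$, and $\rho\ge\epsilon$. Hence the first term has integral $\lesssim r^{n-1}$, and the second has integral $O(\epsilon^{1-\beta}\log(r/\epsilon))$. For small $\epsilon$, the right side of \eqref{bdry} is therefore $\lesssim r^{n-1}$.

Next, $(Q_\epsilon*\sigma)(x)\lesssim\epsilon^{2-\alpha}\rho^{\alpha-3}$, so \eqref{f} gives
\[
k_0e^{f(X)}(Q_\epsilon*\sigma)(x)\lesssim\epsilon^{2-\alpha}\rho^{\alpha-n-2}\omega(B(\xi,\rho))\lesssim\bigl(Q_\epsilon*\omega|_{B(\xi_0,9r)}\bigr)(x).
\]
Since $f^+\le e^f$ and $\omega(B(\xi_0,9r))\approx\omega(B_0)$, the contribution of $f^+$ to \eqref{bdry} is $\lesssim r^{n-1}$ as well. We conclude that
\[
\int_{t=\epsilon}\psi^2f^-(Q_\epsilon*\sigma)\,dx\lesssim r^{n-1}\quad\text{for all small }\epsilon.
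\]
If $\zeta\in A\cap B_0$ and $|x-\zeta|<\epsilon$, then $\psi(x,\epsilon)=1$, $Q_\epsilon(x-\zeta)\approx\epsilon^{-n}$, and $e^{f(x,\epsilon)}\approx k(\zeta,\epsilon)/k_0$. Thus $\int_{B_0}\log^+(k_0/k(\zeta,\epsilon))\,d\sigma(\zeta)\lesssim r^{n-1}$. As $k(\cdot,\epsilon)\to g$ $\sigma$-a.e., Fatou's lemma yields \eqref{log}.

\emph{Step 3: conclusion.} By \eqref{log} and Chebyshev's inequality, for each $\lambda>0$ there is $c(\lambda)>0$ such that $\omega(E)\ge c(\lambda)\omega(B_0)$ whenever $E\subset B_0$ and $\sigma(E)\ge\lambda\sigma(B_0)$.

Let now $B=B(\xi,r)$ and $y$ be as in \eqref{Ainf}. Cover $A\cap B$ by boundedly many dyadic cubes $R$ whose side is a small fixed multiple of $r$. By Lemma~\ref{cfms} and \eqref{growth}, $\omega(R)\approx\omega(B)$, and $\omega$ is doubling on the subcubes of $R$. For each such subcube $Q$ and each Borel $E\subset Q$, we have shown that
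\begin{equation}\label{half}
\sigma(E)\ge\sigma(Q)/2\ \Longrightarrow\ \omega(E)\ge c\,\omega(Q).
\end{equation}
The rest is the argument of Coifman and Fefferman \cite{CF}. The maximal subcubes of $Q$ on which the ratio $\omega/\sigma$ exceeds $2\omega(Q)/\sigma(Q)$ carry at most half of $\sigma(Q)$, hence at most $(1-c)\omega(Q)$. Iterating, we get
\[
\omega(E)/\omega(Q)\le C^j\sigma(E)/\sigma(Q)+(1-c)^j\quad\text{for all }j\ge1.
\]
This is the second inequality of \eqref{Ainf} on cubes. It implies \eqref{half} with the two measures interchanged, and the same argument then gives the first inequality. Summing over the cubes $R$ completes the proof.\qed

\subsection{The rectifiable part of a regular set}

An $(n-1)$-regular set $A$ is the union of a rectifiable Borel set $A_{\rm rect}$ and a purely unrectifiable one, uniquely up to $\sigma$-null sets \cite[Theorem~15.6]{M}.

\begin{theorem}\label{rectpart}
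If $A$ is $(n-1)$-regular, $1<\alpha<2$, and $y\in\R^n\setminus A$, then $\sigma|_{A_{\rm rect}}$ is absolutely continuous with respect to $\e_y^A$.
\end{theorem}

\begin{proof}
We use a comparison argument familiar for $\alpha=2$. If the theorem fails, there are a Lipschitz graph $\Gamma$ and a compact $F\subset A\cap\Gamma$ such that $\sigma(F)>0$ and $\e_z^A(F)=0$ for all $z\notin A$. By the density theorem and Egorov's theorem, we may assume that $\sigma(B(x,s)\setminus\Gamma)=o(s^{n-1})$ uniformly in $x\in F$.

Write $\rho_z:=\dist(z,\Gamma)$. By the regularity of $A$, there is then $\delta>0$ such that $B(z,2\rho_z)\cap F=\varnothing$ whenever $z\in A$ and $0<\rho_z<\delta$. Shrink $F$ once more so that $(\diam F/\delta)^{n-\alpha}\le1/2$.

Let $h(z):=\e_z^\Gamma(F)$. We claim that $h\le1-c$ on $A\setminus\Gamma$ for some $c>0$. If $\rho_z\ge\delta$, then evaluating $\ka\e_z^\Gamma\le\ka\e_z$ at a point of $F$ gives $h(z)\le1/2$. If $\rho_z<\delta$, let $\xi\in\Gamma$ be nearest to $z$. On $B(z,\rho_z/2)$, the Green function of $\Gamma$ with pole $z$ is at least $|\cdot-z|^{\alpha-n}-(\rho_z/2)^{\alpha-n}$. So Lemma~\ref{cfms}(a) gives $\e_z^\Gamma(B(\xi,\rho_z/2))\ge c$. This ball misses $F$, which proves the claim.

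For $z\notin A\cup\Gamma$ we have $\e_z^{A\cup\Gamma}(F)\le\e_z^A(F)=0$. By the strong Markov property,
\[
h(z)=\int_{A\setminus\Gamma}h\,d\e_z^{A\cup\Gamma}\le1-c.
\]
Thus $h\le1-c$ off $\Gamma$, while $h>0$ by Theorem~\ref{direct}.

Since $\Gamma$ is Lebesgue null, the stable process $(Y_t)$ almost surely does not jump onto it. So at the hitting time $T_j$ of the closed $1/j$-neighbourhood of $\Gamma$ it is still off $\Gamma$, and $T_j$ increases to the hitting time $T$ of $\Gamma$. By quasi-left-continuity and martingale convergence, $h(Y_{T_j})\to1$ on the event $\{Y_T\in F\}$. This event has positive probability, a contradiction.
\end{proof}

\section{Blow-ups shared by infinitely many orders}

Let $\mathcal P$ consist of all hyperplanes and all unions of two parallel hyperplanes. For $n\ge4$, let $\mathcal C$ consist of the isometric images of the cone $\{x_4^2=x_1^2+x_2^2+x_3^2\}\subset\R^n$. The image of $\{x_1=\dots=x_4=0\}$ is called the \emph{spine} of the cone. For $n\le3$, let $\mathcal C:=\varnothing$.

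\begin{theorem}\label{rigid}
Let $n-2<d<n$, and let $\mathcal A\subset(n-d,2)$ have an accumulation point in $(n-d,2)$. Let $\sigma_i$ be measures with uniform $d$-growth, concentrated on Borel subsets of sets $A_i$. Suppose that they converge vaguely to a measure $\nu\ne0$ with support $S$ such that
\[
\nu(B(a,r))\approx r^d\quad\text{for all }a\in S,\ r>0.
\]
Suppose also that for each $\alpha\in\mathcal A$ there are $c_i>0$ and poles $y_i\to\infty$ for which $c_i\e_{y_i}^{A_i}\to\nu$ vaguely. Then $d=n-1$, $S\in\mathcal P\cup\mathcal C$, and $\nu$ is a constant multiple of $\Ha^{n-1}|_S$.
\end{theorem}

\subsection{Uniformly distributed measures}

A measure $\nu$ is \emph{uniformly distributed} if, for each $r$, the value $\nu(B(a,r))$ is the same at all points $a$ of its support. Kirchheim and Preiss \cite{KiP} proved that the support is then a real analytic variety. Kowalski and Preiss \cite{KoP} proved that if this value is $cr^{n-1}$, then $\nu$ is a multiple of $\Ha^{n-1}$ on a hyperplane or on a member of $\mathcal C$. Write
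\[
G_s(a):=\int e^{-s|z-a|^2}\,d\nu(z).
\]
The next proof uses the Gaussian moments of Preiss \cite{P}.

\begin{lemma}\label{classify}
Let $\nu\ne0$ be uniformly distributed with support $S$, and let $\nu(B(a,r))\approx r^{n-1}$ for all $a\in S$ and $r>0$. Then $S\in\mathcal P\cup\mathcal C$, and $\nu$ is a constant multiple of $\Ha^{n-1}|_S$.
\end{lemma}

\begin{proof}
Suppose first that $S$ is contained in a member of $\mathcal P$. Then $\nu=b\Ha^{n-1}|_S$ for a function $b\approx1$. The ratio $\nu(B(a,r))/r^{n-1}$ converges as $r\to0$ at Lebesgue points, and it does not depend on $a\in S$. So $b$ is constant, and $S$ has density $1$ within the relevant hyperplane at \emph{each} of its points. A nonempty proper closed subset of a hyperplane cannot have this property, since it is touched by a ball lying in its complement. Thus $S\in\mathcal P$.

We may now assume that $0\in S$ and that $S$ spans $\R^n$. Let $\mathbb E_s$ denote the mean with respect to $e^{-s|z|^2}d\nu(z)/G_s(0)$. Under these measures, $\sqrt s\,z$ has uniformly bounded exponential moments. For $a\in S$, the equality $G_s(a)=G_s(0)$ means that $\mathbb E_se^{2s\,a\cdot z}=e^{s|a|^2}$. Expanding as $s\to0$ gives
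\[
2a\cdot m_s+a\cdot T_sa=|a|^2+O(\sqrt s),\qquad m_s:=\mathbb E_sz,\quad T_s:=2s\,\mathbb E_s(z\otimes z).
\]
The matrices $T_s$ are bounded, and $\tr T_s=-2s\,\partial_s\log G_s(0)$. Since $G_s(0)\approx s^{-(n-1)/2}$, the mean value theorem provides $s_i\to0$ with $\tr T_{s_i}\to n-1$. Pass to a subsequence along which $T_{s_i}\to T$. As $S$ spans $\R^n$, the vectors $m_{s_i}$ converge to some $m$. Hence $S$ lies in the zero set of
\[
q(a):=a\cdot Na-2a\cdot m,\qquad N:=\mathrm{Id}-T,\quad\tr N=1.
\]

Suppose that $|\nabla q(a_i)|\to\infty$ for some $a_i\in S$. We have $q(a_i+x)=\nabla q(a_i)\cdot x+x\cdot Nx$, so a vague limit of the translates $\nu(a_i+\cdot)$ is supported in a hyperplane. This limit is uniformly distributed, with the same masses of balls as $\nu$. By the first paragraph these masses equal $cr^{n-1}$, and the Kowalski--Preiss theorem applies to $\nu$.

Otherwise $Na$ is bounded on $S$, so $S$ stays at a bounded distance from $\ker N$. The growth of $\nu$ prevents $S$ from staying at a bounded distance from a subspace of codimension $2$. Hence $N=e\otimes e$ for a unit vector $e$. Both $a\cdot e$ and $2a\cdot m=(a\cdot e)^2$ are now bounded on $S$, so for the same reason $m$ is a multiple of $e$. Then $\{q=0\}\in\mathcal P$, and the first paragraph applies.
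\end{proof}

\subsection{Proof of Theorem~\ref{rigid}}

We may assume that $0\in S$. Let $m:=1$ if $d\le n-1$ and $m:=2$ otherwise. Then $0<\beta<m$ for all $\alpha\in(n-d,2)$. Fix a finite real combination $\lambda=\sum_k\lambda_k\e_{a_k}$, with $a_k\in S$, that annihilates the polynomials of degree less than $m$. We first show that
\begin{equation}\label{const}
\int\ka\lambda\,d\nu=0\quad\text{for }\alpha\in\mathcal A.
\end{equation}
The integral converges absolutely, since $\ka\lambda(z)=O(|z|^{\alpha-n-m})$ at infinity.

Put $\mu_i:=c_i\e_{y_i}^{A_i}$, and let $u_i$ be the corresponding Green functions. For large $R$, let $\varphi_R$ be a continuous cutoff for $B(0,3R)$ equal to $1$ on $B(0,2R)$. For large $i$, the function
\[
h_i:=c_iu_i+\ka(\varphi_R\mu_i)
\]
is nonnegative, and it is $\alpha$-harmonic in $B(0,2R)$. By \eqref{green}, it equals $\ka(\varphi_R\mu_i)$ $\sigma_i$-a.e. So Lemma~\ref{harnack} and \eqref{pot} give
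\[
h_i(0)\,\sigma_i(B(0,R))\lesssim\int_{B(0,R)}h_i\,d\sigma_i\lesssim R^\beta\mu_i(B(0,3R)).
\]
Thus $\limsup_ih_i(0)\lesssim R^\beta$. By Lemma~\ref{harnack} again, a subsequence of $(h_i)$ converges on $B(0,R)$, with all derivatives, to a function $h$ such that $|\nabla^mh|\lesssim R^{\beta-m}$. The constant does not depend on $R$.

Let $\chi$ be continuous with compact support in $B(0,R)$. By \eqref{pot}, the singularity of the kernel is uniformly integrable, so $\ka(\chi\sigma_i)\to\ka(\chi\nu)$ locally uniformly. We may therefore pass to the limit in
\[
\int\chi h_i\,d\sigma_i=\int\ka(\chi\sigma_i)\,\varphi_R\,d\mu_i.
\]
It follows that $h=\ka(\varphi_R\nu)$ $\nu$-a.e.\ in $B(0,R)$. Both sides being continuous, they agree on $S\cap B(0,R)$. By Taylor's formula,
\[
\int\varphi_R\,\ka\lambda\,d\nu=\sum_k\lambda_kh(a_k)=O(R^{\beta-m}).
\]
Letting $R\to\infty$ proves \eqref{const}.

We now let $\alpha$ vary. We have
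\[
\int\Bigl|\sum_k\lambda_ke^{-s|z-a_k|^2}\Bigr|\,d\nu(z)\le C_\lambda\,s^{-d/2}\min\{1,s^{m/2}\}.
\]
Hence the Mellin transform
\[
\mathcal M(\alpha):=\int_0^\infty s^{(n-\alpha)/2}\sum_k\lambda_kG_s(a_k)\,\frac{ds}s
\]
converges absolutely and is holomorphic in the strip $n-d<\operatorname{Re}\alpha<n-d+m$. This strip contains the interval $(n-d,2)$, on which $\mathcal M(\alpha)=\Gamma(\frac{n-\alpha}2)\int\ka\lambda\,d\nu$. By \eqref{const}, $\mathcal M$ vanishes identically. Fourier uniqueness on a vertical line gives $\sum_k\lambda_kG_s(a_k)=0$ for all $s>0$.

Since $\lambda$ was arbitrary, $G_s$ agrees on $S$ with a polynomial of degree less than $m$. This polynomial is constant even when $m=2$. Indeed, $G_s$ is bounded, so otherwise $S$ would lie in a slab, which is impossible for $d>n-1$. By uniqueness for the Laplace transform, $\nu$ is uniformly distributed. Its support is then an analytic variety, and so its dimension $d$ is an integer. Thus $d=n-1$, and Lemma~\ref{classify} completes the proof.\qed

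\section{On the singularity of $\e_y^A$ on unrectifiable sets}

\begin{theorem}\label{singular}
Let $A\subset\R^n$ and $y\in\R^n$ be arbitrary, and let $n-2<d<n$. Let $E\subset A$ be a Borel set such that $\Ha^d(E)<\infty$ and
\[
\liminf_{r\to0}\,r^{-d}\,\Ha^d(E\cap B(x,r))>0\quad\text{for $\Ha^d$-a.e. }x\in E.
\]
If $d=n-1$, assume that $E$ is purely unrectifiable. Then $\e_y^A$ and $\Ha^d|_E$ are mutually singular for all but countably many $\alpha\in(n-d,2)$.
\end{theorem}

Up to a null set, $E$ is a countable union of compact sets on each of which $\Ha^d$ has $d$-growth. These sets inherit the density hypothesis \cite[Theorem~6.2]{M}. We may therefore assume that $\sigma:=\Ha^d|_E$ has $d$-growth.

A \emph{blow-up} at $x$ is a vague limit of $r_i^{-d}\sigma(x+r_i\,\cdot)$ with $r_i\to0$. For $\sigma$-a.e.\ $x$, every blow-up $\nu$ satisfies $\nu(B(a,r))\approx r^d$ for all $r>0$ and all $a$ in its support. Moreover, blow-ups of $\nu$ at such points $a$ are multiples of blow-ups of $\sigma$ at $x$ \cite[Lemma~14.7, Theorem~14.16]{M}. We discard the exceptional points.

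\subsection{An auxiliary result}

The following lemma adapts the connectedness argument of Preiss \cite{P} and the projection argument of Marstrand and Mattila \cite[Chapter~16]{M}.

\begin{lemma}\label{mm}
Let $d=n-1$ and $\sigma(F)>0$, where $F\subset E$ is Borel. Suppose that every blow-up at every point of $F$ is a multiple of $\Ha^{n-1}$ on a member of $\mathcal P\cup\mathcal C$. Then $F$ is not purely unrectifiable.
\end{lemma}

\begin{proof}
We first exclude cones. Let $x\in F$, say $x=0$. Blowing up a blow-up at a smooth point, we see that some blow-up at $0$ is flat. Put $\varphi_r(z):=(1-|z|/r)^+$ and
\[
\Theta(\mu,r):=\inf_{S\in\mathcal P}\frac{\int\varphi_r\dist(\cdot,S)\,d\mu}{r\int\varphi_r\,d\mu}.
\]
This quantity is continuous in $r$ and under vague convergence. For a cone whose spine contains $0$, it equals a constant $2\epsilon_1>0$. For any cone through $0$, it tends to $2\epsilon_1$ as $r\to\infty$.

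If some blow-up were a cone, $\Theta(\sigma,r)$ would exceed $\epsilon_1$ for arbitrarily small $r$. Choose $r_i\to0$ giving a flat blow-up, and let $s_i<r_i$ be the largest radius with $\Theta(\sigma,s_i)=\epsilon_1$. Then $r_i/s_i\to\infty$. So a blow-up $\nu$ along $(s_i)$ has $\Theta(\nu,1)=\epsilon_1$ and $\Theta(\nu,r)\le\epsilon_1$ for all $r\ge1$. The first property makes $\nu$ a cone, and the second rules this out.

Thus every blow-up has constant density on a member of $\mathcal P$. Shrinking $F$, we may assume that the lower density of $\sigma$ is bounded below on $F$. By compactness, there is then $c>0$ such that the following holds for each $x\in F$, each integer $L$, and all sufficiently small $s$:
\begin{itemize}
\item[$(*)$] there is a hyperplane $P\ni x$ such that $\sigma(B(z,s/4))\ge cs^{n-1}$ for all $z\in P\cap B(x,Ls)$.
\end{itemize}
Fix a large $L$, and shrink $F$ to a compact set of positive measure on which $(*)$ holds for all $s$ below a common threshold.

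Suppose that $F$ is purely unrectifiable. Let $x_0$ be a $\sigma$-density point of $F$, and let $r\to0$ along a sequence giving a flat blow-up, with plane $P_0\ni x_0$. Each point of $P_0\cap B(x_0,r/2)$ is within $o(r)$ of $F$. By $(*)$, each point of $F':=F\cap\overline{B(x_0,r)}$ is within $o(r)$ of $P_0$. The Besicovitch--Federer theorem \cite[Theorem~18.1]{M} provides an orthogonal projection $\pi$ onto a hyperplane such that $\Ha^{n-1}(\pi F)=0$ and $\pi|_{P_0}$ is $2$-bi-Lipschitz.

Denote discs in that hyperplane by $U(v,s)$. On $U(\pi x_0,r/8)$, the function $s(v):=\dist(v,\pi F')$ is positive a.e.\ and uniformly $o(r)$. By the Vitali covering lemma, there are points $v_i$ of this disc such that, with $s_i:=s(v_i)$, the discs $U(v_i,3s_i)$ are disjoint and
\begin{equation}\label{vitali}
\sum_is_i^{n-1}\gtrsim r^{n-1}.
\end{equation}
Choose $x_i\in F'$ with $|\pi x_i-v_i|=s_i$. For small $r$ we have $x_i\in B(x_0,r/2)$, and all the balls below lie in $B(x_0,r)$. Let $P_i$ be given by $(*)$ for $x_i$ and $s_i$.

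Consider first the indices for which some $z\in P_i\cap B(x_i,Ls_i)$ has $\pi z=v_i$. The corresponding balls $B(z,s_i/4)$ are disjoint and miss $F$. So these indices contribute at most $c^{-1}\sigma(B(x_0,r)\setminus F)=o(r^{n-1})$ to the sum in \eqref{vitali}.

For any other index there is a unit vector $e$ parallel to $P_i$ with $|\pi e|\le1/L$. The $L$ balls $B(x_i+js_ie,s_i/4)$, $0\le j<L$, are disjoint and project into $U(v_i,3s_i)$. So these indices contribute at most $(cL)^{-1}\sigma(B(x_0,r))\lesssim r^{n-1}/L$. For $L$ large, this contradicts \eqref{vitali}.
\end{proof}

\subsection{Proof of Theorem~\ref{singular}}

Let $g_\alpha$ be the density with respect to $\sigma$ of the absolutely continuous part of $\e_y^A$. Let $E_\alpha$ consist of the points $x\in E\setminus\{y\}$ at which $0<g_\alpha(x)<\infty$ and
\[
|\e_y^A-g_\alpha(x)\sigma|(B(x,r))=o(r^d)\quad\text{as }r\to0.
\]
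By the differentiation theorem, $E_\alpha$ agrees $\sigma$-a.e.\ with $\{g_\alpha>0\}$.

Suppose that $\sigma(E_\alpha)>0$ for uncountably many $\alpha$. Then there are $\delta>0$ and distinct orders $\alpha_j$ in a compact subinterval of $(n-d,2)$ with $\sigma(E_{\alpha_j})\ge\delta$. As $\sigma$ is finite, the set $F$ of points lying in infinitely many $E_{\alpha_j}$ has $\sigma(F)\ge\delta$.

Let $x\in F$, and let $\nu$ be a blow-up at $x$ along $(r_i)$. For each $\alpha$ with $x\in E_\alpha$, the measures $g_\alpha(x)^{-1}r_i^{-d}\e_y^A(x+r_i\,\cdot)$ also converge to $\nu$. So Theorem~\ref{rigid} applies with $A_i:=(A-x)/r_i$, $y_i:=(y-x)/r_i$, and $\mathcal A:=\{\alpha_j:\ x\in E_{\alpha_j}\}$. It shows that $d=n-1$ and that $F$ satisfies the hypothesis of Lemma~\ref{mm}. This contradicts the pure unrectifiability of $E$.\qed

\begin{corollary}\label{structure}
Let $A$ be $d$-regular, where $n-2<d<n$, and put $A_{\rm rect}:=\varnothing$ if $d\ne n-1$. For all $\alpha\in(n-d,2)$ outside a countable set and all $y\in\R^n\setminus A$, the absolutely continuous part of $\e_y^A$ with respect to $\Ha^d|_A$ has the same null sets as $\Ha^d|_{A_{\rm rect}}$.
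\end{corollary}

\begin{proof}
Combine Theorem~\ref{rectpart} with Theorem~\ref{singular}, applied to bounded pieces of $A\setminus A_{\rm rect}$, and recall that the null sets of $\e_y^A$ do not depend on $y$.
\end{proof}

\begin{example}
Let $n=2$. On any compact connected $1$-regular set, $\gamma_A$ is an $A_\infty$ weight with respect to length for every $\alpha\in(1,2)$, however many components the complement has. On the four-corner Cantor set and on the von Koch curve, $\e_y^A$ is singular with respect to the natural Hausdorff measure for all but countably many $\alpha\in(2-d,2)$.
\end{example}

\section{A characterization of uniform rectifiability}

\begin{theorem}\label{converse}
For a $d$-regular set $A\subset\R^n$, where $n-2<d<n$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] $d=n-1$ and $A$ is uniformly rectifiable.
\item[\rm(ii)] The $\alpha$-harmonic measure of $A$ is of class $A_\infty$ for every $\alpha\in(n-d,2)$.
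\item[\rm(iii)] The same holds for a set of orders having an accumulation point in $(n-d,2)$.
\end{itemize}
No uniformity in $\alpha$ is required. If $A$ is compact, it suffices in {\rm(ii)} and {\rm(iii)} that \eqref{Ainf} hold for the equilibrium measure $\gamma_A$.
\end{theorem}

In view of Theorem~\ref{direct}, only (iii)$\Rightarrow$(i) needs proof. Take distinct orders $\alpha_j$ from (iii) converging to a point of $(n-d,2)$. For a fixed pole, almost every point of $A$ belongs to all the sets $E_{\alpha_j}$ of the preceding section. Theorem~\ref{rigid}, applied at such a point, gives $d=n-1$.

\subsection{Auxiliary results}

Call $(x,s)\in A\times(0,\diam A)$ \emph{$(\alpha,M)$-good} if $Ms\le\diam A$ and there are $c>0$ and $y\notin A\cup B(x,Ms)$ such that
\[
D_{x,Ms}(c\,\e_y^A,\sigma)\le M^{-n-1}.
\]

\begin{lemma}\label{good}
For each $j$ and each $M\ge1$, the pairs that are not $(\alpha_j,M)$-good form a Carleson set.
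\end{lemma}

\begin{proof}
Here the constants may depend on $j$ and $M$. Fix $\xi\in A$, $r\le\diam A$, and a pole $y\notin A\cup B(\xi,4r)$, taking $y=\infty$ if the hypothesis concerns $\gamma_A$. Write $\omega:=\e_y^A=g\sigma$. It suffices to consider $x\in B(\xi,r)$ and $s\le c_0r$, with $c_0$ a small constant. Then $A\cap B(x,Ms)$ lies in a cube $Q$ of one of the finitely many dyadic systems, with $\ell(Q)\approx Ms$ and $\diam Q<r/2$.

Put $k_Q:=\omega(Q)/\sigma(Q)$ and
\[
e(Q):=\sum_{Q'}\frac{\sigma(Q')}{\sigma(Q)}\log\frac{k_Q}{k_{Q'}}\ge0,
\]
where $Q'$ runs over the subcubes lying $N$ generations below $Q$. Pinsker's inequality gives
\[
\sum_{Q'}|k_{Q'}/k_Q-1|\,\sigma(Q')\le\sqrt{2e(Q)}\,\sigma(Q).
\]
Replacing a Lipschitz test function by a constant on each $Q'$, we deduce that
\[
D_{x,Ms}(\omega/k_Q,\sigma)\lesssim\ell(Q')/\ell(Q)+\sqrt{e(Q)}.
\]
So there are $N$ and $\delta>0$ such that $(x,s)$ is good whenever $e(Q)\le\delta$.

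For any cube $R$ of the size and location considered, telescoping and Jensen's inequality give
\[
\sum_{Q\subset R}e(Q)\sigma(Q)\le N\int_R\log(k_R/g)\,d\sigma\lesssim N\sigma(R).
\]
The last estimate holds because, by the first inequality in \eqref{Ainf}, the proportion of $R$ on which $g<e^{-t}k_R$ decays exponentially in $t$. Hence the cubes with $e(Q)>\delta$ satisfy $\sum\sigma(Q)\lesssim r^{n-1}$. Each cube $Q$ accounts for a set of pairs of $d\sigma\,ds/s$-measure $\lesssim\sigma(Q)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{approx}
For each $\eta>0$, the pairs $(x,s)$ such that $d_{x,s}(A,S)>\eta$ for all $S\in\mathcal P\cup\mathcal C$ form a Carleson set.
\end{lemma}

\begin{proof}
By Lemma~\ref{good}, it suffices to find $i$ such that none of these pairs is $(\alpha_j,i)$-good for all $j\le i$. If there is no such $i$, choose an offending pair $(x_i,s_i)$ for each $i$, and put $A_i:=(A-x_i)/s_i$. Along a subsequence, $\Ha^{n-1}|_{A_i}$ converges vaguely to a measure $\nu$ that is regular at all scales, and $A_i$ converges locally in the Hausdorff sense to its support $S$. By goodness, the hypotheses of Theorem~\ref{rigid} hold with $\mathcal A:=\{\alpha_j\}$. Hence $S\in\mathcal P\cup\mathcal C$, while $d_{0,1}(A_i,S)\to0$. This is a contradiction.
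\end{proof}

\subsection{Proof of Theorem~\ref{converse}}

It remains to remove the cones from Lemma~\ref{approx}. Every $S\in\mathcal C$ has the following elementary properties.
\begin{itemize}
\item[(C1)] If $z\in S$ is at distance $a\ge2s$ from the spine, then $d_{z,s}(S,P)\lesssim s/a$ for the tangent plane $P$ at $z$.
\item[(C2)] Each ball $B(z,s)$ with $z\in S$ contains a point of $S$ at distance at least $s/2$ from the spine.
\item[(C3)] There is $\epsilon_0=\epsilon_0(n)>0$ such that, if the spine meets $B(x,r/4)$, then $S\cap B(x,r/2)$ is not contained in the $\epsilon_0r$-neighbourhood of any member of $\mathcal P$.
\end{itemize}

Fix a dyadic system. Let $r_Q$ be a fixed multiple of $\ell(Q)$, so large that $Q\subset B(x_Q,r_Q/20)$. Given $\epsilon<\epsilon_0/4$, call $Q$ \emph{flat} if $d_{x_Q,r_Q}(A,S)\le\epsilon$ for some $S\in\mathcal P$. Call it \emph{approximable} if $d_{x_Q,r_Q}(A,S)\le\eta$ for some $S\in\mathcal P\cup\mathcal C$. We choose $N$ large in terms of $\epsilon$, and then $\eta<\epsilon$ small in terms of $\epsilon$ and $N$. By the \emph{descendants} of $Q$ we mean its subcubes $N$ generations below.

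Let $Q$ be approximable by $S$. If $S\in\mathcal P$, all its descendants are flat. Suppose that $S$ is a cone. By (C2) and regularity, a part of $Q$ of measure at least $c\sigma(Q)$ lies at distance at least $cr_Q$ from the spine, where $c\in(0,1/5)$ does not depend on $\epsilon$, $N$, or $\eta$. By (C1), every descendant containing a point that far from the spine is flat. If moreover $Q$ itself is flat, then (C3) shows that the spine misses $B(x_Q,r_Q/4)$, and so all the descendants are flat.

Fix a cube $R$. Among its subcubes $j$ generations below, let $a_j$ be the total measure of those that are not flat, and $b_j$ the total measure of those that are not approximable. We have just proved that
\[
a_{j+N}\le(1-c)a_j+b_j.
\]
If $Q$ is not approximable, then every pair $(x,s)\in Q\times(2r_Q,3r_Q)$ has $d_{x,s}(A,S)>\eta/3$ for all $S\in\mathcal P\cup\mathcal C$. So Lemma~\ref{approx} gives $\sum_jb_j\le C_\eta\sigma(R)$, and therefore
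\[
\sum_ja_j\le c^{-1}(N+C_\eta)\,\sigma(R).
\]
Finally, each pair $(x,s)$ can be assigned a cube $Q\ni x$ with $2s\le r_Q\lesssim s$. If this cube is flat, then $d_{x,s}(A,S)\lesssim\epsilon$ for some $S\in\mathcal P$. Since $\epsilon$ was arbitrary, (DS) shows that $A$ is uniformly rectifiable.\qed

\end{document}
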